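# The complexity of block-structured integer programming: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of integer programming for every block structure, with the block size and the largest matrix entry as parameters. Exactly three cases occur. The problem is fixed-parameter tractable in strongly polynomial and near-linear time, or it is W[1]-hard but polynomial for fixed parameters, or it is NP-hard for constant parameters. Explicit subgraphs of the block pattern separate the cases. The first case strictly contains the previously known fixed-parameter tractable block structures, including 4-block programs. We also determine exactly which block structures have bounded, and which have polynomial, Graver norm.

## 1. Introduction

We study

$$\min\{w^{\mathsf T}x : Ax=b,\ l\le x\le u,\ x\text{ integral}\}.\tag{IP}$$

The data are integral, the bounds $l\le u$ are finite, and the entries of $A$ have absolute value at most $\Delta$. The matrix is given in sparse form, and $n$ is its number of rows plus columns. The *incidence graph* $G(A)$ joins row $\rho$ to column $c$ when $A_{\rho c}\ne0$.

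### Previous results

Tractable block structures have been discovered one at a time.

- (IP) is fixed-parameter tractable (FPT) in $\Delta$ and the primal or dual treedepth [2, 3]. This covers $n$-fold, tree-fold, two-stage and multistage programs.
- Cslovjecsek, Eisenbrand, Hunkenschröder, Rohwedder and Weismantel [1] obtained strongly polynomial, near-linear time for $n$-fold programs and dual treedepth. Primal treedepth followed in [4].
- 4-block programs are polynomial for fixed parameters [5]. Building on Ligthart [6], Jansen, Ohnesorge and Wambsganz [7] and Koutecký, Lassota and Ligthart [8] recently proved them FPT. The 4-block algorithm of [8] is near-linear up to a factor polylogarithmic in $\|u-l\|_\infty$, and [8] also gives a strongly FPT variant. Their most general FPT class is bounded primal or dual treedepth plus boundedly many columns.
- (IP) is NP-hard for $\Delta=1$ and incidence treedepth 5 [9].

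These results leave open which block structures are tractable, and how far the running time of [1] extends. We answer both questions.

### The classification

A *pattern* is a bipartite graph whose sides are called rows and columns. A matrix $A$ *has pattern $G$ with block size $k$* if there is an at most $k$-to-one map $\pi:V(G(A))\to V(G)$ sending rows to rows, columns to columns and edges to edges. Thus $A$ consists of blocks of size at most $k\times k$, and its nonzero blocks lie on edges of $G$.

A *block structure* is any class $\mathcal G$ of patterns closed under taking subgraphs. The problem $\mathrm{IP}(\mathcal G)$ is (IP) for matrices with a pattern in $\mathcal G$, with parameters $k$ and $\Delta$.

Let $h\ge2$.

- An **$h$-theta** consists of a row and a column, called its *poles*, and $h$ internally disjoint paths between them, each with nonempty interior. A column is **$h$-heavy** if it is a pole of an $h$-theta.
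- An **$h$-sieve** consists of a column $y$ and $h$ disjoint connected subgraphs avoiding $y$, each containing an $h$-theta and a neighbour of $y$.
- A graph is **$h$-shallow** if it has no path on more than $h$ vertices.
- It is **$h$-tame** if it is $h$-shallow and each component has at most $h$ columns that are $h$-heavy.
- It is **$h$-moderate** if it is $h$-shallow and has no $h$-sieve.

A class is *shallow*, *tame* or *moderate* if one value of $h$ works for all its members. Every $h$-tame graph is $(h+1)$-moderate.

**Theorem 1.** *Let $\mathcal G$ be a block structure.*

1. *If $\mathcal G$ is tame, then $\mathrm{IP}(\mathcal G)$ can be solved with $f(k,\Delta)\,n(\log n)^{O_k(1)}$ operations.*
2. *If $\mathcal G$ is moderate but not tame, then it can be solved with $f(k,\Delta)\,n^{O_k(1)}$ operations, and feasibility is W[1]-hard in $k$, even for $\Delta=1$.*
3. *If $\mathcal G$ is not moderate, then feasibility is NP-hard for $k=3$ and $\Delta=2$.*

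Throughout, $f$ denotes a computable function that may change between occurrences. In Theorem 1 it and the implied constants may depend on $\mathcal G$. The operations are arithmetic operations, comparisons and roundings. They act on numbers whose length is at most $f(k,\Delta)$ times a fixed polynomial in the input length. The bound in part 1 is at most $f(k,\Delta)n^{1+o(1)}$, so we obtain the following.

> Unless FPT = W[1], a block structure that admits any FPT algorithm admits one that is strongly polynomial and near-linear.

Let $g_\infty(A)$ be the largest $\ell_\infty$-norm of a Graver element of $A$. Briański et al. [10, Problem 1] ask for a structural characterization of matrices with bounded $g_\infty$. We give one at the level of block structures.

**Theorem 2.** *For matrices with a pattern in $\mathcal G$:*

1. *$g_\infty$ is bounded by a function of $k,\Delta$ if and only if $\mathcal G$ is shallow and, for some $h$, contains no $h$-theta.*
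2. *$g_\infty$ is polynomial in $n$ for all fixed $k,\Delta$ if and only if $\mathcal G$ is moderate.*

The algorithms do not need to know the pattern. They follow from this statement about the incidence graph.

**Theorem 3.** *(IP) can be solved with $f(h,\Delta)\,n(\log n)^{O_h(1)}$ operations if $G(A)$ is $h$-tame, and with $f(h,\Delta)\,n^{O_h(1)}$ operations if $G(A)$ is $h$-moderate.*

**Examples.** With bounded primal or dual treedepth, one side of $G(A)$ has bounded degree, so there is no large theta. Adding boundedly many columns keeps these classes tame. Hence all the FPT structures listed above fall under part 1 of Theorem 1. The following are not covered by the earlier algorithms.

- Every tree pattern of bounded depth is tame, however often linking rows and linking columns alternate. One example is a family of two-stage programs coupled by a few constraints on their first-stage variables.
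- If those constraints may also involve second-stage variables, the structure falls under part 2.
- A family of 4-block programs coupled by a few constraints also falls under part 2. Coupling them by a variable instead gives part 3.

We do not optimize $f$, and we claim no improvement in the parameter dependence for previously known classes.

## 2. Preliminaries

Write $x\sqsubseteq y$ if $x_iy_i\ge0$ and $|x_i|\le|y_i|$ for all $i$. A sum is *conformal* if each summand is $\sqsubseteq$ the total. *Graver elements* are the $\sqsubseteq$-minimal nonzero integer kernel vectors. *Circuits* are the primitive integer kernel vectors of minimal support, and they are Graver elements. We use five facts. For the first two see [18].

**(F1)** An integer kernel vector is a conformal sum of Graver elements. A real kernel vector is a conformal sum of positive multiples of circuits, with no more terms than there are columns. Hence $g_\infty(A)$ is at most $n$ times the largest norm of a circuit.

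**(F2)** If $\varphi$ is separable convex, possibly with value $+\infty$, and $g\sqsubseteq x'-x$, then
$$\varphi(x+g)+\varphi(x'-g)\le\varphi(x)+\varphi(x').$$

**(F3)** A zero-sum sequence of integer vectors in $[-\gamma,\gamma]^r$ can be partitioned into zero-sum groups of at most $(2r\gamma+1)^r$ terms. This follows from the Steinitz lemma [12]. In particular, suppose an integer row $a$ satisfies $|ag|\le\gamma$ for all Graver elements $g$ of a matrix. After $a$ is appended, every new Graver element is a conformal sum of at most $2\gamma+1$ old ones.

**(F4)** (Klein [11].) There is a computable $\kappa(r,\gamma)$ with the following property. Take any number of nonempty finite multisets of nonzero integer vectors, all in one orthant of $[-\gamma,\gamma]^r$. If they have equal sums, then they have nonempty submultisets of size at most $\kappa$ with equal sums.

**(F5)** Let $N=s\cdot s!$. Positive integers of size at most $s$ with total $KN$ can be partitioned into $K$ groups of total $N$. Indeed, repeatedly bundle equal numbers into bundles of total $s!$. The leftover has total less than $N$ and divisible by $s!$. Complete it to one group using bundles, and distribute the remaining bundles evenly.

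In an $h$-shallow graph we use a depth-first search (DFS) forest. Write $T_v$ for the subtree at $v$. The *root path* of $v$ includes $v$ and has at most $h$ vertices. Each $T_v$ is connected, and every edge joins a vertex to one of its ancestors. In particular there are at most $hn$ edges.

Put $\widehat A=[A\mid -I]$. Its graph arises from $G(A)$ by attaching a pendant column to every row. This lengthens paths by at most two vertices and creates no $h$-theta or $h$-sieve. So all hypotheses on $G(A)$ used below pass to $G(\widehat A)$, with $h+2$ in place of $h$. In particular, Theorem 3 also covers inequality constraints.

**Lemma 4.** *If $A$ has an $h$-tame (or $h$-moderate) pattern $G$ with block size $k$, then $G(A)$ is $h'$-tame (respectively $h'$-moderate), with $h'$ computable from $h$ and $k$.*

*Proof.* In a DFS forest of $G$, replace each vertex by a chain of its preimages. The result has depth at most $hk$, and every edge of $G(A)$ joins a vertex to an ancestor. So paths in $G(A)$ have fewer than $\ell=2^{hk}$ vertices.

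Consider $k(hs+j)$ disjoint vertex sets of size at most $s$ in $G(A)$. At most $k$ of their images contain any one vertex. We can therefore greedily select $h$ sets whose images are disjoint and avoid $j$ prescribed vertices.

Apply this to the path interiors of a $t$-theta, where $t=k(h\ell+2)$. It shows that the image contains an $h$-theta on the images of the poles. So in the tame case each component of $G(A)$ has at most $kh$ columns that are $t$-heavy.

Now let $h'=k(h(t+1)\ell+1)$. Each subgraph of an $h'$-sieve can be trimmed to a $t$-theta and one path, hence to at most $(t+1)\ell$ vertices. The same selection then gives an $h$-sieve in $G$. So this $h'$ works in both cases. ∎

## 3. Matrices without large thetas

Part (b) below is the dilated integer decomposition property, which Ligthart [6] established for the classical block structures.

**Proposition 5.** *Suppose $G(A)$ is $h$-shallow and has no $h$-theta. There are positive integers $\gamma,M$, computable from $h,\Delta$, such that:*

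*(a) $g_\infty(A)\le\gamma$.*

*(b) Let $x$ be integral with $Ax=K\beta$, where $K$ is a positive integer and all entries of $\beta$ are multiples of $M$. Then $x$ is a conformal sum of $K$ integer vectors $x_i$ with $Ax_i=\beta$.*

*Proof.* For a row set $I$, let $A_I$ consist of these rows and all columns. Call $I$ *$(\gamma,M)$-good* if $A_I$ satisfies (b) and every Graver element $g$ of $A_I$ satisfies
$$\|g\|_\infty\le\gamma\quad\text{and}\quad\|Ag\|_\infty\le\gamma.$$
The second inequality concerns all rows of $A$, including those outside $I$. Goodness persists when $\gamma$ is increased or $M$ is replaced by a multiple. The empty set is $(\max(1,\Delta),1)$-good.

**Balancing.** Let $I$ be good, and let the linear map $L$ consist of $r$ coordinates or rows of $A$. We claim that the pieces in (b) for $A_I$ can be chosen so that
$$\|Lx_i-Lx_j\|_\infty\le2r^2\gamma\quad\text{for all }i,j.\tag{1}$$

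Choose them to minimize $\sum_i\|Lx_i\|_2^2$. Write $x_j-x_i$ as a conformal sum of Graver elements $g_t$ of $A_I$, and put $\eta=L(x_j-x_i)/2$. A vertex of the nonempty polytope $\{0\le\mu\le1:\sum_t\mu_tLg_t=\eta\}$ has at most $r$ fractional entries. Rounding it down gives a subsum $g$ with $\|Lg-\eta\|_\infty\le r\gamma$.

The vectors $x_i+g$ and $x_j-g$ lie coordinatewise between $x_i$ and $x_j$, so they are valid replacement pieces. The replacement changes the minimized sum by $2(\|Lg-\eta\|_2^2-\|\eta\|_2^2)$. Hence $\|\eta\|_2\le r^{3/2}\gamma$, which gives (1).

**Adding a row.** Let $I$ be $(\gamma,M)$-good and let $\rho$ be another row. By (F3), both Graver bounds hold for $I\cup\{\rho\}$ with $(2\gamma+1)\gamma$.

For (b), put $s=4\gamma+1$ and $N=s\cdot s!$. Suppose $A_{I\cup\{\rho\}}x=K\beta$ with $\beta$ divisible by $MN$. Split $x$ into $KN$ pieces with $A_Ix_i=\beta_I/N$, balanced for $L=A_\rho$. The integers $A_\rho x_i-\beta_\rho/N$ sum to zero and have absolute value at most $2\gamma$. By (F3) they form zero-sum groups of size at most $s$. By (F5) these merge into $K$ groups of $N$ pieces each. The sums of these groups prove (b) with modulus $MN$.

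**Joining subtrees.** Let $T_1,\dots,T_m$ be the child subtrees of a vertex $v$, and let $Y$ be the set of columns on the root path of $v$. Let $I_j\subseteq T_j$ be $(\gamma,M)$-good row sets. We show that $I=\bigcup_jI_j$ is good, with constants independent of $m$.

Rows in $T_j$ involve only columns in $Y\cup T_j$. Write $x^j$ and $x_Y$ for the restrictions of a vector $x$ to $Y\cup T_j$ and to $Y$, padded with zeros.

Let $g$ be a Graver element of $A_I$. If it is nonzero outside $Y\cup\bigcup_jT_j$, it is a signed unit vector. Otherwise, if $g_Y=0$, it is supported on one $T_j$ and is a Graver element of $A_{I_j}$. The bounds hold in both cases.

In the remaining case, decompose each $g^j$ conformally into Graver elements of $A_{I_j}$. None of them vanishes on $Y$, since it would then be a proper conformal part of $g$ in $\ker A_I$. Apply (F4) to their $Y$-parts. The selected subsums agree on $Y$, so they combine to a nonzero kernel vector $\sqsubseteq g$, which must equal $g$. Thus each $g^j$ is a sum of at most $\kappa$ Graver elements of $A_{I_j}$, and
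$$\|g^j\|_\infty,\ \|Ag^j\|_\infty\le\kappa\gamma.$$
This bounds $g$. It also bounds $A_\rho g$ for every row $\rho$ that lies in some $T_j$.

For any other row $\rho$, write
$$A_\rho g=A_\rho g_Y+\sum_jA_\rho(g^j-g_Y).$$
Each term has absolute value at most $(1+h\Delta)\kappa\gamma$. Suppose the term for $j$ is nonzero. Then $T_j$ contains a neighbour of $\rho$. It also contains a neighbour of some $y\in Y$, since otherwise $g^j-g_Y$ would be a proper conformal part of $g$ in $\ker A_I$. Being connected, $T_j$ contains the interior of a path from $\rho$ to $y$. As there is no $h$-theta, each $y$ accounts for fewer than $h$ indices $j$. So the sum has at most $h^2$ nonzero terms, and $A_\rho g$ is bounded.

For (b), put $c=2h^2\gamma$, $s=\kappa(h+1,2c+1)$ and $N=s\cdot s!$. Suppose $A_Ix=K\beta$ with $\beta$ divisible by $MN$. Split each $x^j$ into $KN$ pieces with $A_{I_j}$-image $\beta_{I_j}/N$, balanced on the coordinates $Y$.

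From the $Y$-part of every piece subtract $\lfloor x_Y/(KN)\rfloor-c\mathbf1$, and append a coordinate equal to 1. By (1), this gives for each $j$ a multiset of vectors with entries in $[0,2c+1]$. These multisets have equal sums.

Repeated use of (F4) partitions the pieces of each $x^j$ into groups of size at most $s$, such that the size and the $Y$-sum of the $t$-th group do not depend on $j$. Use (F5), in the same way for all $j$, to merge them into $K$ groups of $N$ pieces. Corresponding group sums agree on $Y$, so they combine to the required $K$ vectors. The columns outside $Y\cup\bigcup_jT_j$ are zero in $A_I$, and we assign those coordinates of $x$ to the first vector.

**Conclusion.** By induction on the height of $v$, every row set in $T_v$ is good: join the child subtrees, then add $v$ if it belongs to the set. There are at most $h$ levels, and different components are independent. ∎

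## 4. Matrices without large sieves

**Proposition 6.** *If $G(A)$ is $h$-moderate, then $g_\infty(A)\le f(h,\Delta)\,n^{O_h(1)}$.*

*Proof.* Call a quantity *polynomial* if it has a bound of this form.

**A special case.** Suppose $A=[B\mid E]$, where $E$ has at most $h$ columns and $G(B)$ has no $h$-theta.

Let $B'$ be a nonsingular square submatrix of $B$. Each vector $(B'^{-1}e_i,e_i)$ is proportional to a circuit of $\widehat{B'}$, and Proposition 5 bounds these circuits by some $\gamma$. So, with $D=\gamma!$, the matrix $DB'^{-1}$ is integral with entries bounded by $D\gamma$.

Let $(x,y)$ be a circuit of $A$. If $y=0$, Proposition 5 bounds it. Otherwise delete all columns outside its support. The kernel is now a line, and the remaining columns of $B$ are independent. Choose rows on which they form a nonsingular matrix $B'$, and let $E'$ be the same rows of $E$. The kernel is described by
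$$x=-B'^{-1}E'y,\qquad \bigl(DE-B(DB'^{-1})E'\bigr)y=0.$$
The second system has at most $h$ variables and integer coefficients bounded by $f(h,\Delta)n^2$. By Cramer's rule it has a nonzero integer solution of polynomial norm. Multiplying this solution by $D$ makes $x$ integral too. So circuits have polynomial norm, and by (F1) so do Graver elements.

**The general case.** By (F3), appending a row with entries bounded by $\max(1,\Delta)$ preserves a polynomial Graver bound. We show by induction on the height of $v$ that the system formed by the rows in $T_v$ has such a bound.

Let $Y$ be the set of columns on the root path of $v$. There are three kinds of child subtrees.

1. Those with no neighbour in $Y$ form independent diagonal blocks, covered by induction.
2. Those with a neighbour in $Y$ and no $h$-theta form, together with $Y$, a single system covered by the special case.
3. Those with a neighbour in $Y$ and an $h$-theta number fewer than $h^2$, since there is no $h$-sieve. Each is covered by induction.

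Give each of the at most $h^2$ systems in items 2 and 3 a private copy of $Y$. Their direct sum has polynomial Graver norm. Append at most $h^3$ equations identifying the copies. The Graver elements of the result are those of the joint system, with the $Y$-coordinates repeated. Finally, append $v$ if it is a row. ∎

## 5. A strongly polynomial reduction to a small box

A *soft problem* on $A$ asks to minimize
$$\Phi(x)=\sum_c\varphi_c(x_c)+\sum_\rho\varphi_\rho(A_\rho x)$$
over the integer points of an integral box. Here each $\varphi$ is a finite convex function on $\mathbb R$ that can be evaluated at unit cost. Equivalently, we minimize a separable convex function of $(x,Ax)\in\ker\widehat A$. The *width* is the longest side of the box.

Given (IP), put $U=1+\sum_c(l_c^2+u_c^2)$ and $P=3U^2(1+\|w\|_1)$, and let
$$\Phi(x)=\|x\|_2^2+Uw^{\mathsf T}x+P\|Ax-b\|_2^2.\tag{2}$$
On $[l,u]$ the first term varies by less than $U$, and the first two together vary by less than $P$. So if (IP) is feasible, every integer minimizer of (2) is an optimal solution of (IP). It therefore suffices to solve this soft problem.

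The next lemma is the classical proximity argument of [16].

**Lemma 7.** *If $\hat x$ minimizes $\Phi$ over the real box, then some integer minimizer lies within $\ell_\infty$-distance $n\,g_\infty(\widehat A)$ of $\hat x$.*

*Proof.* Identify $x$ with $(x,Ax)$, and take an integer minimizer $z$ closest to $\hat x$ in $\ell_1$-norm. By (F1), $z-\hat x=\sum_t\lambda_tg_t$ conformally, with at most $n$ circuits $g_t$. If some $\lambda_t\ge1$, then (F2) gives
$$\Phi(\hat x+g_t)+\Phi(z-g_t)\le\Phi(\hat x)+\Phi(z).$$
So $z-g_t$ is a closer integer minimizer, a contradiction. ∎

As in [1], we compute $\hat x$ by Megiddo's parametric search [13]. The quadratic terms in (2) let us treat rows and columns alike, so they may be nested in any order.

**Proposition 8.** *If $G(A)$ is $h$-shallow, the real minimizer of (2) over $[l,u]$ can be computed with $f(h)\,n(\log n)^{O_h(1)}$ operations. The numbers involved have length at most $f(h)$ times a fixed polynomial in the input length.*

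*Proof.* Introduce a free variable $\lambda_\rho$ for every row. Then $z=(x,\lambda)$ has one coordinate for each vertex of $G(A)$. Define an affine map $Qz+q$ by
$$(Qz+q)_c=x_c+\tfrac12Uw_c+\sum_\rho A_{\rho c}\lambda_\rho,\qquad (Qz+q)_\rho=\lambda_\rho/P-A_\rho x+b_\rho.$$
With infinite bounds on the row coordinates, the optimality conditions are
$$l_i\le z_i\le u_i,\qquad (Qz+q)_i>0\Rightarrow z_i=l_i,\qquad (Qz+q)_i<0\Rightarrow z_i=u_i.\tag{3}$$

The matrix $Q$ is a positive diagonal matrix plus a skew-symmetric matrix supported on $G(A)$. So, for small $\varepsilon>0$, projecting $z-\varepsilon(Qz+q)$ onto the box is a contraction, and (3) has a unique solution. The same holds when some coordinates are fixed arbitrarily and their conditions are dropped.

Fix a vertex $v$ and values $a$ for its proper ancestors. Let $z^v(a)$ be the solution on $T_v$, and let $t^*$ be its $v$-coordinate. Let $z(t)$ be obtained by also fixing $z_v=t$ and solving on the child subtrees, which are then independent. Put $\psi(t)=(Qz(t)+q)_v$.

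Let $d=z(t)-z(t')$ with $t\ne t'$. By (3), $(Qd)_id_i\le0$ for every proper descendant $i$ of $v$. Hence
$$(\psi(t)-\psi(t'))(t-t')\ge d^{\mathsf T}Qd>0.$$
So $\psi$ is strictly increasing. If $l_v$ is finite and $\psi(l_v)\ge0$, then $t^*=l_v$. If $u_v$ is finite and $\psi(u_v)\le0$, then $t^*=u_v$. Otherwise $t^*$ is the zero of $\psi$.

We construct a deterministic procedure $\mathrm{Locate}(v)$ that does not know $a$. It may submit batches of explicit affine functions and learn their signs at $a$. It returns an explicit affine map $Z$ with $Z(a)=z^v(a)$. At a root all queries are constants, so this solves the problem.

**Probes.** Let $\tau$ be an explicit affine function of $a$. To *probe* $\tau$, run Locate on all children in lockstep for the point $(a,\tau(a))$. Substitute $\tau$ into their queries and merge their simultaneous batches. Their outputs give affine expressions for $z(\tau(a))$ and $\psi(\tau(a))$. One more query gives the sign of the latter.

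**The procedure.** First probe the finite endpoints, and return if one of them is $t^*$. From now on a probe compares $\tau(a)$ with $t^*$.

Run the children in lockstep for the unknown point $(a,t^*)$. Each query has the form $\alpha(a)+\beta t$ with $\beta$ an explicit number. Pass on the queries with $\beta=0$. The others ask to compare $t^*$ with the thresholds $-\alpha(a)/\beta$.

For each batch, sort these thresholds with a sorting network of depth $O(\log^2n)$. Each comparison is an affine query in $a$. Then locate $t^*$ among the thresholds by binary search, using $O(\log n)$ probes. If a probe hits $t^*$, return its solution. Otherwise answer the batch and continue.

Suppose the children finish. Every query that depends on $t$ was nonzero at $t^*$, so they would have made the same run for all $t$ near $t^*$. Their outputs therefore give an affine expression for $\psi$ that is valid near $t^*$. Its slope in $t$ is positive. Solve for its zero as an affine function of $a$, substitute into the outputs, and return.

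**Cost.** Batches at $v$ have at most $|T_v|$ queries. Let $R_j$ bound the number of batches, and $C_j$ the work per vertex of $T_v$, when $v$ has height $j$. Taking $R_0=C_0=1$,
$$R_j=O(R_{j-1}^2\log^2n),\qquad C_j=O(hR_{j-1}^2C_{j-1}\log^2n).$$
Since $j\le h$, the operation bound follows.

Store each query and each output map over a common denominator. Let $\sigma_v$ bound the lengths of the resulting integers in all runs of $\mathrm{Locate}(v)$. Let $L_v$ be the encoding length of the data in condition (3) for $v$. Each query or output at $v$ arises from these data and the children's queries and outputs by a constant number of substitutions, subtractions and eliminations of $t$. Hence
$$\sigma_v=O\Bigl(L_v+\sum_{v'\text{ child of }v}\sigma_{v'}\Bigr),$$
and so $\sigma_v\le2^{O(h)}\sum_iL_i$. ∎

Propositions 6 and 8 and Lemma 7 give the following.

**Corollary 9.** *If $G(A)$ is $h$-moderate, then $f(h,\Delta)\,n(\log n)^{O_h(1)}$ operations reduce (IP) to a soft problem on $A$ of width $W\le f(h,\Delta)\,n^{O_h(1)}$.*

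## 6. Solving the soft problem

We may assume $W\ge2$. Linking columns are handled by periodic convexity, following [6]. Linking rows are handled by an exchange property.

**Lemma 10.** *Let $A=[B\mid E]$, where $G(B)$ is $h$-shallow and has no $h$-theta. In a soft problem on $A$, let $V(y)$ be the optimum when the variables of $E$ are fixed to an arbitrary integer vector $y$. There is a computable $M=M(h,\Delta)$ such that*
$$2V(y)\le V(y-e)+V(y+e)$$
*for every integer vector $e$ divisible by $M$.*

*Proof.* Let $z^\pm=(x^\pm,s^\pm)$ consist of the optimal $B$-variables and the row values for $y\pm e$. Then $\widehat Bz^\pm=-E(y\pm e)$. Proposition 5(b) with $K=2$ gives an integer vector $g\sqsubseteq z^+-z^-$ with $\widehat Bg=-Ee$. Both $z^-+g$ and $z^+-g$ are feasible for $y$. Apply (F2) and the convexity of the terms in $y$. ∎

Call $F:\mathbb Z^r\to\mathbb R\cup\{\infty\}$ a *$\gamma$-exchange function* if the following holds whenever $F(\beta)$ and $F(\beta')$ are finite. The difference $\beta'-\beta$ is a sum of integer *steps* of $\ell_\infty$-norm at most $\gamma$, and every subsum $\delta$ of these steps satisfies
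$$F(\beta+\delta)+F(\beta'-\delta)\le F(\beta)+F(\beta').$$

The next lemma adapts the scaling and dynamic-tree method of Hunkenschröder, Koutecký, Levin and Vu [14] to such functions.

**Lemma 11.** *Let $F_1,\dots,F_m$ be $\gamma$-exchange functions on $\mathbb Z^r$ whose domains have diameter at most $D$, where $m,D\ge2$. Given a feasible point of finite value, we can solve*
$$\min\Bigl\{\sum_iF_i(\beta_i):\sum_i\beta_i=0\Bigr\}$$
*with $f(r,\gamma)\,m\log D$ evaluations and $f(r,\gamma)\,m\log m\log D$ further operations.*

*Proof.* Translate the given point to zero, and write $F$ for the total objective. For a power of two $s$, let $\Pi(s,j)$ be the problem restricted to
$$\beta_1,\dots,\beta_j\in s\mathbb Z^r,\qquad\beta_{j+1},\dots,\beta_m\in2s\mathbb Z^r.$$
For $s>D$, zero is optimal. Also $\Pi(2s,m)=\Pi(s,0)$, and $\Pi(1,m)$ is the original problem. So it suffices to pass from $\Pi(s,j-1)$ to $\Pi(s,j)$, a total of $O(m\log D)$ times.

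Let $\beta$ and $\beta'$ be optimal for these two problems, respectively. For each $i$, group the steps from $\beta_i$ to $\beta_i'$ into bundles of $2s$ equal steps, as long as possible. Put the leftover steps into one more bundle. Every bundle has its sum in $s\mathbb Z^r$, with norm at most $2s\gamma(2\gamma+1)^r$. Every bundle except possibly the leftover bundle of index $j$ respects the lattice constraints of $\Pi(s,j-1)$.

All bundles together sum to zero. Divide by $s$ and apply (F3). The exceptional bundle lies in a zero-sum group whose size is bounded in terms of $r,\gamma$. Let $\delta=(\delta_1,\dots,\delta_m)$ be the move made by this group. Then $\beta'-\delta$ is feasible for $\Pi(s,j-1)$, so
$$F(\beta+\delta)\le F(\beta')+F(\beta)-F(\beta'-\delta)\le F(\beta').$$
Thus $\beta+\delta$ is optimal for $\Pi(s,j)$, and $\|\delta\|_1\le Cs$ for a computable $C=C(r,\gamma)$.

To find the best move of this size, keep a balanced binary tree over the indices. Leaf $i$ stores the change in $F_i$ for each allowed move of $\ell_1$-norm at most $Cs$. An inner node stores the cheapest combination of moves below it, for each vector sum and each total norm up to $Cs$. Each table has $f(r,\gamma)$ entries and is computed from the two child tables.

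The best zero-sum move is traced from the root, skipping subtrees of total norm zero. It changes at most $C$ leaves. Relaxing one index, making this move and updating the tree cost $f(r,\gamma)$ evaluations and $f(r,\gamma)\log m$ operations. The tree is rebuilt once for each $s$. ∎

**Proposition 12.** *If $G(A)$ is $h$-shallow and has no $h$-theta, then a soft problem of width $W$ on $A$ can be solved with $f(h,\Delta)\,n(\log nW)^{O(h)}$ operations.*

*Proof.* **Splitting.** Suppose the columns of a soft problem on a submatrix of $A$ are partitioned into $X_1,\dots,X_m$. Suppose also that a set $R$ of at most $h$ rows contains every row that meets two parts.

Let $\Phi_j$ collect the terms of the columns in $X_j$ and of the rows outside $R$ that meet $X_j$. Rows meeting no part contribute constants. Let $F_j(\beta)$ be the minimum of $\Phi_j$, subject to the contribution of $X_j$ to the rows $R$ being $\beta$. Put $F_0(\beta)=\sum_{\rho\in R}\varphi_\rho(-\beta_\rho)$, restricted to the bounding box of all possible values of $-A_Rx$.

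Up to a constant, the soft problem is to minimize $\sum_{j=0}^mF_j(\beta_j)$ subject to $\sum_j\beta_j=0$. Any integer point of the box gives a feasible start. The domains have diameter $O(n\Delta W)$.

The function $F_0$ is a 1-exchange function by (F2). For $j\ge1$, take optimal solutions for two values of $\beta$, together with all their row values. Decompose their difference conformally into Graver elements of $\widehat{A'}$, where $A'$ is the submatrix on the columns $X_j$. The $R$-coordinates of these elements are bounded by Proposition 5(a). By (F2) they are valid steps for $F_j$.

To evaluate $F_j(\beta)$, solve the soft problem on $X_j$ with objective $\Phi_j+P'\|A_Rx-\beta\|_1$, where $P'$ exceeds the variation of $\Phi_j$ on the box. A nonzero penalty at the optimum means $F_j(\beta)=\infty$. A suitable $P'$ is computable in linear time, because a convex function $\varphi$ varies on $[\alpha,\omega]$ by at most
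$$(\omega-\alpha)\max\{|\varphi(\alpha)-\varphi(\alpha-1)|,\ |\varphi(\omega+1)-\varphi(\omega)|\}.$$

So Lemma 11 reduces the soft problem to a total of $f(h,\Delta)\,m\log(nW)$ soft problems on single parts.

**Recursion.** We solve soft problems on the columns of $T_v$ by induction on the height of $v$. Such a problem has size $O(h|T_v|)$.

If $v$ is a column, Lemma 10 shows that the optimum is a convex function of $x_v$ along each residue class modulo $M$. Binary search in each class leaves $O(M\log W)$ problems with $x_v$ fixed. Fixing $x_v$ only shifts the arguments of the row functions. So, whether $v$ is a row or a column, it remains to solve soft problems on the union of the child subtrees $T_j$.

Let $R$ be the set of rows on the root path of $v$. Group the child subtrees into $O(\log n)$ classes according to $\lfloor\log_2|T_j|\rfloor$. Apply splitting twice: first with the classes as parts, and then, within each class, with its subtrees as parts.

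Suppose a call on $T_j$ costs at most $c|T_j|$, where $c\ge1$. Sizes within a class differ by a factor of at most two. So, however the evaluations are distributed among its members, a call on a class costs at most $f(h,\Delta)\,c\log^2(nW)$ times its total size. The outer splitting makes at most $f(h,\Delta)\log^2(nW)$ calls on classes.

Including the binary search, the cost per vertex grows by a factor of at most $f(h,\Delta)\log^5(nW)$ per level. There are at most $h$ levels. ∎

### Proof of Theorem 3

Treat components separately and apply Corollary 9.

**The moderate case.** Use the standard dynamic program on the DFS forest (compare [17]). A state at $v$ specifies the values of the ancestor columns and the contribution of the columns in $T_v$ to each ancestor row. It stores the least total cost of the terms indexed by $T_v$. There are $(n\Delta W)^{O(h)}$ states. Children are merged one at a time by adding their contributions. Then the term of $v$ is added and its coordinate is minimized out. This takes $f(h,\Delta)\,n^{O_h(1)}$ operations.

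**The tame case.** *Mark* a column $c$ if there are a vertex $z$ and a row $\rho$ such that $c$ and $\rho$ lie on the root path of $z$, and at least $h$ child subtrees of $z$ are adjacent to both. All marks can be found in $O(h^2n)$ time, by computing for each subtree its adjacent ancestors. Marked columns are $h$-heavy, so the set $Y$ of marked columns has size $p\le h$.

We claim that an unmarked column $c$ is not $(h+h^h)$-heavy. Consider the paths of a theta with poles $c$ and $\rho$. If neither pole is an ancestor of the other, every path uses a common ancestor, so there are fewer than $h$ paths.

Otherwise let $v$ be the deeper pole. Fewer than $h$ paths have an ancestor of $v$ in their interior. Each remaining interior lies in a child subtree of $v$. Since $c$ is unmarked, every vertex of $T_v$ has at most $h-1$ child subtrees that contain an entire interior. Also, each vertex lies on at most one interior. So the number $q_j$ of interiors inside a subtree with $j$ levels satisfies $q_j\le1+(h-1)q_{j-1}$, and hence $q_j\le h^j$. This leaves fewer than $h^h$ paths and proves the claim.

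Thus Lemma 10 and Proposition 12 apply, with parameter $h+h^h$, after the columns $Y$ are fixed. If $p=0$ we are done. Otherwise it remains to minimize $V(y)$ over the box for $Y$. As in [7, 8], we use two published results.

- **[8], see also [7].** If $F:\mathbb Z^p\to\mathbb R$ satisfies $2F(z)\le F(z-e)+F(z+e)$ for all integer $z,e$, then $z\mapsto F(2pz)$ extends to a convex function on $\mathbb R^p$.
- **[15].** A function on the integer points of a $p$-dimensional ball of radius $R\ge2$ that has a convex extension can be minimized with $f(p)\log R$ comparisons of values and $f(p)(\log R)^{O(1)}$ further operations. (The result holds more generally for discrete convic functions.)

For each $y_0\in l_Y+\{0,\dots,2pM-1\}^p$, where $l_Y$ is the lower corner of the current box, minimize $V(y_0+2pMz)$ over the integer points with $\|z\|_2\le p(W+1)$. These searches cover the box.

To exclude points outside the box, first add $P'\operatorname{dist}(y_c,[l_c,u_c])$ to $\varphi_c$ for each $c\in Y$, using the current bounds. Here $P'$ exceeds the variation of $\Phi$ over the searched range. The problem is still soft, so by Lemma 10 and the first cited result each searched function has a convex extension.

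By the second result, we need $f(h,\Delta)\log W$ evaluations of $V$. Each is supplied by Proposition 12. Since $\log W\le f(h,\Delta)\log n$, the operation bound follows. The function values handled are sums and differences of terms of (2) and penalty terms, so their lengths obey the stated bound. ∎

Together with Lemma 4, this proves the algorithmic parts of Theorem 1.

## 7. Hardness

### Unavoidable patterns

An *$h$-fan* consists of a vertex $z$, called the *hub*, and $h$ branches that share only $z$. Each branch is an $h$-theta together with a *handle*, which is a path from $z$ to a pole that meets the theta only in that pole. A handle may have length zero only if $z$ is the row pole. A fan is *uniform* if all its theta paths have one length and all its handles have one length.

**Lemma 13.** *Let $\mathcal G$ be shallow but not tame. Then there is a fixed choice of hub side, path length and handle length for which $\mathcal G$ contains the uniform $h$-fan for every $h$. If $\mathcal G$ is moderate, the hub is a row. Otherwise it can be chosen to be a column.*

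*Proof.* Let all members of $\mathcal G$ be $\ell$-shallow. An $h\ell^2$-fan in $\mathcal G$ contains a uniform $h$-fan with the same hub, and there are finitely many choices of side and lengths. Also, an $h$-fan with a column hub is an $h$-sieve. So it suffices to find arbitrarily large fans, with column hubs when $\mathcal G$ is not moderate.

Suppose $\mathcal G$ is not moderate, and take an $(h+1)$-sieve with column $y$. Through each of its subgraphs, take a shortest path from $y$ to the theta. If it ends in the interior of a theta path, extend it along that path to a pole and remove that path from the theta. This gives an $h$-fan with hub $y$.

In general, fix $h$, let $t$ be sufficiently large in terms of $h$ and $\ell$, and take a component with more than $t$ columns that are $t$-heavy. Choose a $t$-theta for each of them. Each such theta has a path whose interior avoids any prescribed set of fewer than $t$ vertices. Since paths have at most $\ell$ vertices, all greedy choices below are possible.

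If $h$ of the thetas have the same row pole, greedily choose $h$ paths from each, avoiding the other poles and all earlier paths. This is a fan with handles of length zero.

Otherwise choose $N>(h\ell)^\ell$ thetas with distinct poles, and disjoint paths $Q_1,\dots,Q_N$ joining their respective poles. Contract each $Q_i$ to a *terminal*. The graph remains $\ell$-shallow, so a minimal tree containing all terminals has a vertex of degree at least $h\ell$. Its leaves are terminals. From this vertex, follow each incident edge towards a leaf and stop at the first terminal reached.

Undo the contractions. At least $h$ of these paths start at the same vertex $z$, because each $Q_i$ has at most $\ell$ vertices. They end on distinct $Q_i$. Extend each along its $Q_i$ until it reaches a pole, and use the results as handles. Finally, choose $h$ paths from each corresponding theta greedily. ∎

### Gadgets

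We place variables at column vertices and equations at row vertices. An equation may use only variables at adjacent vertices. The block size is the largest number of objects placed at one vertex.

A *wire* along a path carries one value. It has a variable at each column of the path, and at each interior row an equation making the two neighbouring variables equal. Wire variables get bounds covering the range of the value carried.

In an $h$-theta, place a variable $q$ at the column pole and wire it along all $h$ paths. An equation at the row pole can then express $aq$, for any integer $|a|\le h$, with coefficients in $\{0,\pm1\}$. This places one object at each vertex other than the row pole.

In a fan, the hub is joined to each row pole by the handle, followed if necessary by one theta path. Call this path the *route* of the branch.

### The reductions

**Moderate but not tame.** We reduce from Multicoloured Clique with $t$ colours, which is W[1]-hard [19]. Number the vertices, and use a binary variable for each vertex and each edge. Require exactly one vertex of each colour and exactly one edge for each pair of colours. For each ordered pair of colours $(i,j)$, require that the selected vertex of colour $i$ has the same number as the colour-$i$ endpoint of the selected $\{i,j\}$-edge.

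These are $r=O(t^2)$ equations $\sum_ja_{ij}q_j=b_i$ with polynomially bounded coefficients. Take a uniform fan with a row hub from Lemma 13, with $h$ at least the number of variables and at least every $|a_{ij}|$. Its shape is fixed, so it can be constructed in polynomial time. Place $q_j$ at the column pole of branch $j$.

If the hub is the common row pole, place the $r$ equations there. Otherwise put $r$ wires along each route. At the row pole of branch $j$, set wire $i$ equal to $a_{ij}q_j$. At the hub, require the $i$-th wires to sum to $b_i$. The block size is at most $r+1$, and $\Delta=1$. This completes part 2 of Theorem 1.

**Shallow but not moderate.** As in [9], we use Chinese remaindering. Given a graph, assign distinct odd primes $p_v$ of polynomial magnitude to its vertices. The graph is 3-colourable if and only if some integer $0\le y<\prod_vp_v$ satisfies
$$y\bmod p_v\in[0,2]\quad\text{for every vertex }v,$$
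$$(y-i)\bmod p_up_v\in[1,p_up_v-1]\quad\text{for every edge }uv\text{ and }i\in\{0,1,2\}.$$

Each condition has the form $y-pq-s=i$, where $p$ is polynomially bounded, $s$ lies in a given interval, and $-1\le q\le\prod_vp_v$.

Take a large enough uniform fan with a column hub, and place $y$ at the hub. Use one branch for each condition. Place $q$ at its column pole, the equation at its row pole and $s$ at a neighbour of the row pole. Wire $y$ along the route. The block size is at most 3, and $\Delta=1$.

**Not shallow.** Now $\mathcal G$ contains all paths, and we use the standard binary encoding of Subset Sum. Place variables $(x,t,S)$ at each column of a long path, with $x\in\{0,1\}$ and with $t,S$ between zero and the sum of all items. Each row relates one triple to the next.

For each item, first use the transition $S'=S+t$, $t'=0$, leaving $x'$ free. Then, for each bit $\epsilon$ of the item starting with the most significant, use
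$$x'=x,\qquad S'=S,\qquad t'=2t+\epsilon x.$$
After these transitions, $t$ equals $x$ times the item. End with one more transition of the first kind. Use bounds to set $S=t=0$ at the start and to set the final $S$ to the target. Here $k=3$ and $\Delta=2$.

This completes the proof of Theorem 1. ∎

### Proof of Theorem 2

The upper bounds follow from Lemma 4 and Propositions 5 and 6. For the lower bounds we use three systems with $k\le3$ and $\Delta\le2$. Each has a one-dimensional kernel, whose primitive generator is a Graver element.

- If $\mathcal G$ is not shallow, the equations $x_{i+1}=2x_i$ along a path give $g_\infty=2^{\Omega(n)}$.
- If $\mathcal G$ contains an $h$-theta, the gadget for $s=hq$ gives $g_\infty\ge h$.
- If $\mathcal G$ is shallow but not moderate, use a fan with a column hub to impose $y=p_jq_j$ for the first $m$ primes. Then $n=m^{O(1)}$, while $g_\infty\ge\prod_jp_j\ge2^m$. ∎
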